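# A deterministic Lovász Local Lemma without exponential slack

Claude

*Autonomous unpublished manuscript*

## Abstract

Moser and Tardos left open the derandomization of their local lemma algorithm for dependency graphs of unbounded degree. The known general deterministic polynomial-time algorithms need the stronger condition $epd^{1+\varepsilon}\le 1$. We solve the problem for constraints of any fixed arity: the classical condition $ep(d+1)\le1$ suffices, with arbitrary degree and domain sizes, and so does Shearer's optimal condition with any constant multiplicative slack. For unbounded arity $k$, we lose only a factor $O(k)$ in the variable-occurrence form of the lemma. In particular, $k$-SAT with at most $2^{k-1}/k^2$ occurrences per variable is solvable in deterministic polynomial time. The previous bound was $2^{(1-\varepsilon)k}$.

## 1. Introduction

An instance has $n$ independent variables. Variable $v$ has a finite domain $\Omega_v$ and an explicitly given rational distribution $w_v$. There is also a list of bad events. Event $A$ has probability $p_A$ and depends on a nonempty set $S_A$ of variables. The *arity* is $\max_A|S_A|$. A *solution* is an assignment avoiding every bad event.

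Write $A\sim B$ if $S_A\cap S_B\neq\emptyset$, and let $\mathcal N(A)=\{B:B\sim A\}$, which contains $A$. The local lemma [EL] gives a solution whenever there are $x(A)\in(0,1)$ with

$$p_A\le x(A)\prod_{B\in\mathcal N(A)\setminus\{A\}}(1-x(B))\qquad\text{for all }A. \tag{1}$$

In the symmetric case, every event has probability at most $p$ and at most $d$ other neighbours. Then $ep(d+1)\le1$ implies (1) with all $x(A)\le1/2$.

The optimal condition in terms of the dependency graph is Shearer's [Sh, SS]. Put $\Xi(\mathbf p)=\sum_I(-1)^{|I|}\prod_{A\in I}p_A$, where $I$ ranges over sets of events with pairwise disjoint scopes ("independent sets"). The *Shearer region* consists of the vectors $\mathbf p$ such that $\Xi(\mathbf p')>0$ for all $0\le\mathbf p'\le\mathbf p$.

### Previous results

Moser and Tardos [MT] gave a randomized algorithm under (1), and Kolipaka and Szegedy [KS] extended its analysis to the Shearer region. The best general deterministic polynomial-time results are these.

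- Moser and Tardos [MT] need constant multiplicative slack in (1) and constant degree $d$.
- Chandrasekaran, Goyal and Haeupler [CGH] allow unbounded degree but need slack in the exponent, such as $epd^{1+\varepsilon}\le1$. The exponent of their running time is $O(1/\varepsilon)$. For $k$-SAT they allow each clause $2^{k/(1+\varepsilon)}/e-1$ neighbours.
- Harris [Ha] extends this to the condition that $(p_A^{1-\varepsilon})_A$ lies in the Shearer region.

Thus the general methods lose a factor $d^{\varepsilon}$, even for bounded arity.

### New results

**Theorem 1.** Fix $k\ge1$ and $\varepsilon\in(0,1]$. A solution can be found in deterministic polynomial time for every instance of arity at most $k$, with events given by truth tables, that satisfies either of the following.

- (a) Condition (1) holds with all $x(A)\le1/2$. In particular, $ep(d+1)\le1$ suffices.
- (b) The vector $(1+\varepsilon)\mathbf p$ lies in the Shearer region.

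The degree and the domain sizes are unrestricted, and the weights $x(A)$ need not be supplied.

For unbounded arity, view $A$ as a set of assignments $\omega$ to $S_A$, and define

$$P_A(z)=\sum_{\omega\in A}\ \prod_{v\in S_A}z_{v,\omega_v}.$$

Call the events *tractable* if these polynomials can be evaluated in polynomial time at nonnegative rational points. Equivalently, their probabilities can be computed under any product distribution. Clauses, truth tables and Hamming balls are tractable.

**Theorem 2.** Let $c=1$ if all variables are Boolean, and $c=2^{-23}$ otherwise. Suppose the events are tractable, and we are given rationals $y_v\in(0,1]$ and $\gamma>0$ with

$$\sum_{A:\,v\in S_A}p_A\prod_{u\in S_A}(1+y_u)\le c\,y_v^2-\gamma\qquad\text{for all }v. \tag{2}$$

Then a solution can be found deterministically in time polynomial in the input size and $1/\gamma$. The solution can also be made to avoid a list of tractable *global* events, not counted in (2), whose total probability is at most $\frac12\prod_v(1+y_v)^{-1}$.

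With $y_v$ on the right-hand side, (2) is a standard variable form of the local lemma.

**Corollary 3.** Let $k\ge3$ be part of the input. Consider a CNF formula with exactly $k$ distinct variables per clause, in which each variable occurs in at most $2^{k-1}/k^2$ clauses. A satisfying assignment can be found in deterministic polynomial time.

Moreover, let $r\le n/2$ satisfy $H_2(r/n)\le1-2/(k\ln2)$, where $H_2$ is binary entropy, and let $s\le\frac12\big(e^{2/k}/(1+2/k)\big)^n$. Then $s$ satisfying assignments at pairwise Hamming distance greater than $r$ can be found deterministically in time polynomial in $s$ and the input size.

**What remains open.** For unbounded arity we do not reach the existence threshold. For $k$-SAT that threshold is $(2/e+o(1))2^k/k$ occurrences [GST], so Corollary 3 reduces the gap from $2^{\varepsilon k}$ to $O(k)$. Also, Theorem 2 does not supersede [CGH, Ha] when the arity is polynomial in $d$.

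### The idea and its sources

Goswami and Srinivasan [GS] observe that a local lemma certificate has room for one more global requirement, that of being far from given points. They use this room, with a randomized algorithm, to push solutions away from one another.

We allow such a requirement through the global events of Theorem 2. For derandomization, we push a *fractional* assignment away from a fixed point while keeping a certificate valid. The main step, Lemma 5, shows that a spare dimension for this motion exists until the assignment is integral. The second part of Corollary 3 is a deterministic version of the dispersion theorem of [GS], under our stronger degree hypothesis.

Several other ideas are borrowed.

- Counting dimensions against constraints goes back to Beck and Fiala [BF].
- Rounding by gradient and negative-curvature steps, with a concave reserve for each unfinished variable, appears in recent Kadison–Singer algorithms such as [EJ].
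- Harvey, Srivastava and Vondrák [HSV] round product measures inside the Shearer region, in subexponential time.
- Our certificate strengthens a weighted form of the counting condition of Rosenfeld and of Wanless and Wood [WW].
- Section 4 uses the resampling table and witness-size argument of [MT].

## 2. A convex function for each variable

For $z\in[0,1]^q$, write $Z=\sum_az_a$ and $y=Z-1$. For a symmetric matrix $M$, let $e_j(M)$ be the $j$-th elementary symmetric function of its eigenvalues.

**Lemma 4.** There is an explicit continuous function $\Gamma:[0,1]^q\to\mathbb R_{\ge0}$, zero where $y\le0$ and rational where $y>0$, with the following properties.

- **(G1)** $\Gamma(z)\le\max(y,0)$, and setting a coordinate $z_a$ to zero lowers $\Gamma$ by at most $z_a$.
- **(G2)** If $0<y\le1$, then $\Gamma(z)\ge cy^2$. Here $c=1$ for $q=2$, and $c=2^{-23}$ in general.
- **(G3)** Suppose $y>0$, and restrict all indices to the support of $z$. There are $\kappa_a>0$ with $\kappa_a\ge\partial_a\Gamma(z)$ such that the matrix
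$$M_{ab}=\sqrt{\frac{z_az_b}{\kappa_a\kappa_b}}\;\partial_a\partial_b\Gamma(z)$$
is positive semidefinite and has $e_2(M)>1$.

*Proof.* Assume $y>0$. Dots denote derivatives along a direction $t$.

**The case $q=2$.** Put $b=z_1-z_2$, $\psi=1-b^2$ and $\Gamma=y^2/\psi$. Since $z\in[0,1]^2$, we have $y\le1-|b|\le\psi\le1$. Hence $y^2\le\Gamma\le y\le\min(z_1,z_2)$, which gives (G1) and (G2).

Take $\kappa_a=\partial_a\Gamma=(2y/\psi)(1\pm yb/\psi)$. Both numbers are positive, and their product is at most $4y^2/\psi^2$. Also

$$\ddot\Gamma=\frac2\psi\Big(\dot y+\frac{2yb\dot b}{\psi}\Big)^2+\frac{2y^2}{\psi^2}\dot b^2.$$

So the Hessian is positive definite. Its determinant is $4y^2/\psi^3$ in the coordinates $(y,b)$, and $16y^2/\psi^3$ in the coordinates $z$. As $4z_1z_2=(1+y)^2-b^2>\psi$,

$$e_2(M)=\det M>\frac\psi4\cdot\frac{\psi^2}{4y^2}\cdot\frac{16y^2}{\psi^3}=1.$$

**General $q$.** Put $x=z/Z$ and

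$$\psi=Z-\frac{\|z\|^2}{Z},\qquad \rho=\frac y\psi,\qquad h(\rho)=2^{-22}\rho^2(1+\rho)^{18},\qquad\Gamma=\psi\,h(\rho).$$

These formulas are unaffected by zero coordinates. Since $\|z\|^2\le Z$, we have $y\le\psi\le Z$, so $y/Z\le\rho\le1$. This gives $\Gamma\le y$ and (G2).

We have $\partial_a\psi=1-2x_a+\|x\|^2\ge0$, so

$$\partial_a\Gamma=h'-(\rho h'-h)\,\partial_a\psi\le h'(\rho)\le h'(1)=\tfrac{11}{16}.$$

This proves (G1) and lets us take $\kappa_a=h'(\rho)$. Differentiating twice gives

$$\ddot\Gamma=\frac{h''}{\psi}(\dot y-\rho\dot\psi)^2+\frac{2(\rho h'-h)}{Z}\,\|t-\dot yx\|^2. \tag{3}$$

Let $r=\rho h'/h=2+18\rho/(1+\rho)$ and $\beta=2(1-1/r)\ge1$. Because $r$ increases with $\rho$, we have $\rho h''/h'\ge r-1$.

Let $f$ be the unit vector $(\sqrt{x_a})_a$, and let $\Pi=I-ff^{\mathsf T}$. Substituting $t_a=\sqrt{z_a}\,\xi_a$ in (3) and dividing by $h'$ shows that $M=uu^{\mathsf T}+T$, where

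$$\langle u,\xi\rangle=\sqrt{\frac{h''}{h'\psi}}\,(\dot y-\rho\dot\psi),\qquad T=\beta\rho\,\Pi\operatorname{diag}(x)\Pi.$$

Thus $M\succeq0$ and $Tf=0$. Further,

$$\operatorname{tr}T=\beta\rho(1-\|x\|^2)=\frac{\beta y}Z,\qquad\|T\|\le\frac\beta Z.$$

For $\xi=f$ we have $\dot y=\sqrt Z$ and $\dot\psi=\psi/\sqrt Z$, so $\dot y-\rho\dot\psi=1/\sqrt Z$. Hence $\langle u,f\rangle^2\ge(r-1)/(yZ)$. Using $u^{\mathsf T}Tu\le\|\Pi u\|^2\operatorname{tr}T$, we get

$$e_2(M)=e_2(T)+\|u\|^2\operatorname{tr}T-u^{\mathsf T}Tu\ \ge\ e_2(T)+\frac{\beta(r-1)}{Z^2}.$$

Finally, $\rho\ge y/Z$ gives $r\ge2+18y/(1+2y)$.

If $y\le1$, then $\beta(r-1)\ge1+6y>Z^2$, and we are done since $e_2(T)\ge0$.

If $y\ge1$, then $r\ge8$ and $\beta\ge7/4$. Moreover,

$$e_2(T)\ge\tfrac12\operatorname{tr}T\,(\operatorname{tr}T-\|T\|)\ge\frac{\beta^2y(y-1)}{2Z^2}.$$

Therefore $Z^2e_2(M)\ge12+\frac32y(y-1)>(1+y)^2$, because $y^2-7y+22>0$. ∎

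We will use (G3) through one consequence. If $M$ has eigenvalues $m_1,\dots,m_{q'}$, then

$$\sum_i\frac{m_i}{1+m_i}=\frac{\sum_jj\,e_j(M)}{\sum_je_j(M)}>1,$$

since the numerator exceeds the denominator by at least $e_2(M)-1$. Equivalently,

$$\operatorname{tr}\big((I+M)^{-1}\big)<q'-1. \tag{4}$$

## 3. Proof of Theorem 2

### 3.1 States and the potential

A *state* gives each variable a vector $z_v\in[0,1]^{\Omega_v}$. Each variable is either *active* or *fixed*. For a fixed variable, $z_v$ is the indicator vector of its value. The positive coordinates of active variables are *live*. All derivatives below are taken in the live coordinates.

Let $\Gamma_v$ be the function of Lemma 4 for $\Omega_v$. For active $v$, define the *load* and the *gap*

$$\ell_v(z)=\sum_{A:\,v\in S_A}P_A(z),\qquad g_v(z)=\Gamma_v(z_v)-\ell_v(z).$$

Let $P_0$ be the sum of the polynomials of the global events. Put

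$$N=\sum_v|\Omega_v|,\qquad\Lambda=2\lceil n/\gamma\rceil+4N+4,\qquad\delta=\frac1{6N^3\Lambda^2}.$$

The potential is

$$\Phi(z)=\sum_{v\text{ active}}\frac1{g_v(z)}+\Lambda P_0(z)+\sum_{i\text{ live}}(3z_i-z_i^2).$$

The last sum is the distance term. Up to a constant, it is minus the squared distance from $(\frac32,\dots,\frac32)$.

We maintain two invariants.

- **(I1)** All gaps are positive, and $\Phi\le\Lambda-1$.
- **(I2)** No bad event whose variables are all fixed holds.

By (I1), we have $g_v\ge1/\Lambda$, $\ell_v\le N$ and $P_0<1$.

**Initialization.** Set $z_v=(1+y_v)w_v$. By hypothesis, $\ell_v\le cy_v^2-\gamma<1$ and $P_0\le1/2$. Whenever some $z_{v,a}\ge1$, fix $v$ to $a$. This only decreases coordinates, so every $P_A$ stays below $1$, and (I2) holds. The remaining variables are active, and have $g_v\ge\gamma$ by (G2). Thus initially

$$\Phi\le n/\gamma+\Lambda/2+2N\le\Lambda-2.$$

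### 3.2 There is always a spare direction

**Lemma 5.** Suppose some variable is active and all gaps are positive. Then either $\partial_i\Phi\ge1$ for some live coordinate $i$, or $\nabla^2\Phi$ has an eigenvalue less than $-2$.

*Proof.* Let $\pi_v=g_v^{-2}$, evaluated at the current state and treated as a constant. Put

$$F=\sum_{v\text{ active}}\pi_v\ell_v+\Lambda P_0.$$

This polynomial has nonnegative coefficients. Each monomial contains at most one coordinate of each variable, to the first power.

Assume all $\partial_i\Phi<1$. For $i=(v,a)$,

$$\partial_i\Phi=\partial_iF-\pi_v\,\partial_a\Gamma_v+(3-2z_i).$$

As $3-2z_i\ge1$, it follows that $\partial_iF\le\pi_v\kappa_{v,a}$, with $\kappa$ from (G3).

Let $D$ be the positive diagonal matrix with entries $D_{ii}=\pi_v\kappa_{v,a}/z_i$. Let $R\succeq0$ be block diagonal with blocks $\pi_v\nabla^2\Gamma_v$. Then

$$\nabla^2\Phi=(\nabla^2F-R)+2\sum_vg_v^{-3}\,\nabla g_v\nabla g_v^{\mathsf T}-2I. \tag{5}$$

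We claim that $Q=\nabla^2F+D$ is positive semidefinite. For a monomial $m=\prod_{i\in J}z_i$,

$$t^{\mathsf T}(\nabla^2m)\,t=m\Big[\Big(\sum_{i\in J}\frac{t_i}{z_i}\Big)^2-\sum_{i\in J}\frac{t_i^2}{z_i^2}\Big]\ge-\sum_i\frac{\partial_im}{z_i}\,t_i^2.$$

Summing over the monomials of $F$ proves the claim.

The diagonal blocks of $\nabla^2F$ vanish, so $Q$ and $D$ have the same diagonal blocks. Let $B=D+R$, which is positive definite and block diagonal. Suppose there are $n'$ active variables and $N'$ live coordinates. By (4),

$$\operatorname{tr}(B^{-1}Q)=\operatorname{tr}(B^{-1}D)=\sum_{v\text{ active}}\operatorname{tr}\big((I+M_v)^{-1}\big)<N'-n',$$

where $M_v$ is the matrix of (G3) at $z_v$.

The positive semidefinite matrix $B^{-1/2}QB^{-1/2}$ therefore has fewer than $N'-n'$ eigenvalues that are at least $1$. So $Q-B=\nabla^2F-R$ is negative definite on a subspace of dimension $n'+1$.

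That subspace contains a nonzero vector $t$ orthogonal to all $n'$ vectors $\nabla g_v$. By (5), $t^{\mathsf T}(\nabla^2\Phi)t<-2\|t\|^2$. ∎

### 3.3 The algorithm

Call a live coordinate $(v,a)$ *blocked* if some bad event has $v$ as its only active variable and would hold if $v$ were fixed to $a$. While an active variable remains, apply the first available rule.

1. If a live coordinate is blocked or is at most $\delta$, set it to zero.
2. If a live coordinate has $z_{v,a}\ge1-\delta$, fix $v$ to $a$.
3. Otherwise take the descent step described below.

**Rules 1 and 2.** Each application removes a live coordinate, so there are at most $N$ applications. Rule 2 preserves (I2), because Rule 1 was unavailable. We now bound the effect of these rules on $\Phi$.

- Deleting a blocked coordinate $(v,a)$ lowers $\ell_v$ by at least $z_{v,a}$. By (G1), no gap decreases.
- Deleting a coordinate of size at most $\delta$ lowers each gap by at most $\delta$, again by (G1).
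- Rule 2 multiplies each load, and $P_0$, by at most $1/(1-\delta)\le1+2\delta$.

In every case, each remaining gap falls by at most $2\delta N\le1/(2\Lambda)$. It therefore stays positive, and its reciprocal rises by at most $4\delta N\Lambda^2$. The term $\Lambda P_0$ rises by at most $2\delta\Lambda$, and the distance term does not rise.

So one application raises $\Phi$ by at most $6\delta N^2\Lambda^2=1/N$, and all applications together raise it by at most $1$. Since descent steps will lower $\Phi$, (I1) is maintained.

**Smoothness.** When Rule 3 applies, all live coordinates lie in $(\delta,1-\delta)$. By (G1), every active variable has $\sum_az_{v,a}-1\ge g_v\ge1/\Lambda$. Within distance $\delta/(2N)$ of the current state, the following hold.

- Live coordinates change by factors in $1\pm1/(2N)$, so $\ell_v\le2N$ and $P_0\le2$. Each partial derivative of order $j$ of one of these polynomials is at most $(2/\delta)^j$ times its value.
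- The denominators in $\Gamma_v$ are bounded powers of $Z\ge1$ and $\psi\ge y\ge1/(2\Lambda)$.

Thus all derivatives of $g_v$ and $P_0$ of order at most three are bounded by a fixed polynomial in $N$ and $\Lambda$. On a smaller ball of inverse-polynomial radius, all gaps stay at least $1/(2\Lambda)$.

Hence there is an integer $H$, given by a fixed polynomial in $N$ and $\Lambda$, with the following property. Within distance $1/H$ of the current state, live coordinates lie in $(0,1)$, gaps are positive, and the first three derivatives of $\Phi$ along unit directions are at most $H$ in absolute value.

**The descent step.** The gradient and Hessian of $\Phi$ can be computed exactly, because derivatives of multilinear polynomials are differences of evaluations. Put $\lambda=1/(4H)$.

If some $\partial_i\Phi\ge1$, decrease $z_i$ by $\lambda$. This changes $\Phi$ by at most $-\lambda+H\lambda^2/2\le-\lambda^2/12$.

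Otherwise, by Lemma 5, the rational matrix $\nabla^2\Phi+I$ is not positive semidefinite. Symmetric Gaussian elimination and rescaling give a rational $t$ with

$$\tfrac12\le\|t\|\le1,\qquad t^{\mathsf T}(\nabla^2\Phi)t\le-\|t\|^2.$$

Choose its sign so that $\langle\nabla\Phi,t\rangle\le0$, and move by $\lambda t$. By Taylor's theorem, $\Phi$ changes by at most $-\lambda^2/8+H\lambda^3/6=-\lambda^2/12$.

In either case, round the live coordinates to multiples of $\lambda^2/(24HN)$. This keeps bit lengths bounded, stays inside the ball, and costs at most $\lambda^2/24$. Each descent step therefore lowers $\Phi$ by at least $\lambda^2/24$.

**Termination.** Since $\Phi\ge0$, there are at most $24\Lambda/\lambda^2$ descent steps. At the end all variables are fixed. By (I2), the assignment is a solution. Also $P_0$ now counts the global events that hold, and $P_0<1$. This proves Theorem 2. ∎

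### 3.4 Proof of Corollary 3

Use uniform bits, $y_v=2/k$ and $\gamma=1/(4k^2)$. The left side of (2) is at most

$$\frac{(1+2/k)^k}{2k^2}<\frac{3.7}{k^2}<y_v^2-\gamma.$$

So Theorem 2 finds a satisfying assignment.

For the second claim, follow [GS] and find the assignments one at a time. The global events are the Hamming balls of radius $r$ around the earlier assignments. Their polynomials are computable by dynamic programming. Each ball has probability at most $2^{(H_2(r/n)-1)n}\le e^{-2n/k}$. Their total probability is thus at most $\frac12(1+2/k)^{-n}$, as required. ∎

## 4. Proof of Theorem 1

We apply Theorem 2 to the resampling table of the Moser–Tardos algorithm. The new bad events are witnesses of constant size. Their total probability at a variable decays exponentially with their size, while the loss in Theorem 2 grows only polynomially.

We need the following special case of Theorem 2.

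> **(∗)** Suppose the events are tractable and have arity at most $K$. If the events involving any one variable have total probability at most $2^{-25}K^{-2}$, a solution can be found in deterministic polynomial time.

To obtain it, take $y_v=1/K$ and $\gamma=2^{-25}K^{-2}$, and use $e+1<4$.

### 4.1 Witnesses have small total weight

Given a sequence $A_1,\dots,A_j$ of events, order its positions by the transitive closure of the relation "$i<i'$ and $A_i\sim A_{i'}$". The resulting labelled poset, up to isomorphism, is a *heap*. A heap with a unique maximal element is a *pyramid*. Write $\mathbf p^W$ for the product of the probabilities of the labels of $W$, with multiplicity.

We use Viennot's identity of formal power series [Vi]:

$$-\ln\Xi(\mathbf p)=\sum_{W\text{ pyramid}}\frac{\mathbf p^W}{|W|}. \tag{6}$$

It also holds numerically throughout the Shearer region. Indeed, the series of $-\ln\Xi(t\mathbf p)$ in $t$ has nonnegative coefficients, and the function has no singularity on $[0,1]$. By Pringsheim's theorem, its radius of convergence exceeds $1$.

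Say that $W$ *involves* $v$ if $v\in S_A$ for some label $A$ of $W$.

**Lemma 6.** Suppose $(1+\varepsilon)\mathbf p$ lies in the Shearer region, and put $\theta=1+\varepsilon/3$. For every variable $v$,

$$\sum_{W\text{ involving }v}\frac{\theta^{|W|}\,\mathbf p^W}{|W|}\le\ln\frac4\varepsilon,$$

where the sum is over pyramids.

*Proof.* Let $\phi(t)$ be the value of $\Xi$ at the vector with entries $t\theta p_A$ for $v\in S_A$, and $\theta p_A$ otherwise. Since $\theta^2\le1+\varepsilon$, this vector is in the Shearer region for $0\le t\le\theta$.

An independent set contains at most one event with $v\in S_A$, so $\phi$ is affine. As $\phi(\theta)>0$, we get $\phi(1)\ge(1-1/\theta)\phi(0)$. By (6), the sum in question equals $\ln(\phi(0)/\phi(1))$, which is at most $\ln(1+3/\varepsilon)\le\ln(4/\varepsilon)$. ∎

### 4.2 Proof of part (b)

Choose a positive integer $L=O(\varepsilon^{-1}\log(2k/\varepsilon))$ with

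$$kL\,\theta^{-L}\ln(4/\varepsilon)\le2^{-25}(k^2L)^{-2}. \tag{7}$$

Introduce independent table entries $X_{v,j}$ with distribution $w_v$, for $0\le j<kL$.

For each pyramid $W$ with $L\le|W|\le kL$, define an event $E_W$ on the table as follows. An element $i$ of $W$ with label $A$ *reads* the entries $X_{v,j(i,v)}$ for $v\in S_A$. Here $j(i,v)$ counts the elements strictly below $i$ whose labels involve $v$. The event $E_W$ says that every element's label holds on the entries that element reads.

The elements involving a given variable form a chain, so distinct elements read disjoint sets of entries. Consequently:

- $\Pr[E_W]=\mathbf p^W$;
- the polynomial of $E_W$ is a product of polynomials $P_A$;
- $E_W$ has arity at most $K=k^2L$.

As $kL$ is constant, we can list these pyramids without repetition in polynomial time, by enumerating sequences of events.

By Lemma 6, the events $E_W$ involving any one table entry have total probability at most $kL\theta^{-L}\ln(4/\varepsilon)$. By (7) and (∗), we can find in deterministic polynomial time a table on which no $E_W$ holds.

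Now run the Moser–Tardos algorithm on this table. Start with the values $X_{v,0}$. While some bad event holds, *resample* the first such event by advancing each of its variables to its next table entry.

The sequence of resampled events defines a heap. The *witness* of a resampling is the pyramid consisting of it and everything below it. Each element of a witness reads exactly the values on which its label was found to hold. This is because all earlier resamplings that share a variable with it lie below it.

We claim that every witness has fewer than $L$ elements. Otherwise, consider the first witness $W$ with $|W|\ge L$. It consists of its top element together with at most $k$ earlier witnesses, namely those of the most recent resamplings of the top element's variables. Hence

$$|W|\le1+k(L-1)\le kL.$$

Then $E_W$ holds on the table, a contradiction.

The resamplings involving one variable form a chain, so each variable is resampled fewer than $L$ times. The table is never exhausted, and the algorithm reaches a solution within $nL$ resamplings. ∎

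### 4.3 Proof of part (a)

We show that, for bounded arity, (1) already has constant slack with respect to the Shearer region. Define

$$Z_A(\mu)=\sum_{\substack{I\subseteq\mathcal N(A)\\ I\text{ independent}}}\ \prod_{B\in I}\mu_B.$$

We use the cluster-expansion criterion ([BFPS]; see [Ha, §2] for this form): if $\mu>0$ and $p_AZ_A(\mu)\le\mu_A$ for all $A$, then $\mathbf p$ lies in the Shearer region.

Put $\mu_A=x(A)/(1-x(A))\le1$. Condition (1) becomes

$$p_A\prod_{B\in\mathcal N(A)}(1+\mu_B)\le\mu_A. \tag{8}$$

Let $\tau=1/(48k^2)$ and $\eta=\ln(1+\tau^2/3)/(2k^2)$. Call $B$ *heavy* if $\mu_B\ge\tau$, and *light* otherwise. Put $\eta_B=\eta$ for heavy $B$ and $\eta_B=2k\eta$ for light $B$. Set $\mu'_B=e^{\eta_B}\mu_B\le2\mu_B$. We will prove

$$e^{\eta/12}\,p_AZ_A(\mu')\le\mu'_A\qquad\text{for all }A. \tag{9}$$

Fix $A$. Under $\Pr_t$, draw an independent set $I\subseteq\mathcal N(A)$ with probability proportional to $\prod_{B\in I}e^{t\eta_B}\mu_B$. Then

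$$\Delta:=\ln\frac{Z_A(\mu')}{Z_A(\mu)}=\int_0^1\sum_B\eta_B\Pr\nolimits_t[B\in I]\,dt.$$

We have $\Pr_t[B\in I]\le\mu'_B/(1+\mu'_B)$. Also $|I|\le k$, because $\mathcal N(A)$ is a union of at most $k$ cliques.

**Case 1: some clique in $\mathcal N(A)$ splits into two parts of $\mu$-weights $a,b\ge\tau$.** An independent set uses at most one member of this clique, so

$$\frac{\prod_{B\in\mathcal N(A)}(1+\mu_B)}{Z_A(\mu)}\ge\frac{(1+a)(1+b)}{1+a+b}\ge1+\frac{\tau^2}3=e^{2k^2\eta}\ge e^\Delta.$$

By (8), $p_AZ_A(\mu')\le\mu_A\le e^{-\eta}\mu'_A$, which gives (9).

**Case 2: there is no such clique.** In each of the cliques covering $\mathcal N(A)$, the light events have total weight less than $3\tau$. Otherwise they could be split greedily as in Case 1. So light events contribute at most $2k\eta\cdot2\cdot3k\tau=\eta/4$ to $\Delta$.

- If $A$ is light, heavy events contribute at most $k\eta$, and $\eta_A=2k\eta$.
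- If $A$ is heavy, it is the only heavy member of $\mathcal N(A)$, since we are not in Case 1. It contributes at most $2\eta/3$, and $\eta_A=\eta$.

In both situations $\Delta\le\eta_A-\eta/12$. Since (8) gives $p_AZ_A(\mu)\le\mu_A$, inequality (9) follows.

Thus $(1+\eta/12)\mathbf p$ lies in the Shearer region. As $\eta$ depends only on $k$, part (b) applies. ∎
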